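\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ser}[1]{[\![#1]\!]}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Bounded Solutions to the g-SQG Equation with Regular Level Sets]
{Sharp Well-Posedness for Bounded Solutions to the g-SQG Equation with Regular Level Sets}
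\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the generalized SQG equation on the plane with $\alpha\in(0,\frac12)$ is locally well-posed for merely bounded data whose level sets form a foliation of Gevrey class $\frac1{2\alpha}$. The data need not be continuous, monotone, or of bounded variation across their level sets, and the velocity need not be Lipschitz. For $C^\gamma$ data with $\gamma<2\alpha$ the Gevrey index becomes $\frac1{2\alpha-\gamma}$, and this includes the SQG equation for every $\gamma\in(0,1)$. These indices are optimal. For any larger one, there are data such that the level sets of every Lagrangian solution instantly acquire unbounded total curvature.
\end{abstract}

\maketitle

\section{Introduction}

We study the \emph{generalized surface quasi-geostrophic equation (g-SQG)}
\begin{equation}\label{1.1}
\partial_t\theta+u(\theta)\cdot\nabla\theta=0
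\end{equation}
on $\R^2$. Its velocity is
\begin{equation}\label{1.2}
u(\theta):=\nabla^\perp K*\theta,\qquad K(x):=-\frac1{2\alpha|x|^{2\alpha}},
\end{equation}
where $\alpha\in(0,1)$, $x^\perp:=(-x_2,x_1)$, and $\nabla^\perp:=(-\partial_{x_2},\partial_{x_1})$. Thus $u(\theta)$ is a positive multiple of $-\nabla^\perp(-\Delta)^{-1+\alpha}\theta$, and the convolution is a principal value when $\alpha\ge\frac12$. The case $\alpha=\frac12$ is the SQG equation \cite{CMT}, while the limit $\alpha\to0$ corresponds to the Euler equation. We write $\theta^t:=\theta(t,\cdot)$.

For the Euler equation, bounded and integrable vorticity suffices for well-posedness \cite{Yud}. No such theorem is available when $\alpha>0$, and the local theory has two branches. The first treats solutions with Lipschitz velocities \cite{CCW,CCCGW,CMT}. For $\alpha<\frac12$ it reaches down to $C^\gamma$ data with $\gamma>2\alpha$, and it fails at $\gamma=2\alpha$ \cite{CJK}. Further ill-posedness results at and below the Lipschitz threshold appear in \cite{CLM,CM,JK}, and the forced equation has non-unique solutions below it \cite{CFMS}. The second branch treats finitely many patches with regular boundaries \cite{CCCGW,Gan,GP,JZ2,Rod}. These solutions are discontinuous, but they are constant along a few smooth curves, and this compensates for their roughness.

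Jeon and Zlato\v s \cite{JZ} asked whether the same compensation occurs for general solutions with regular level sets. They showed that $H^2$ level sets persist when $\theta$ has a modulus of continuity $\varpi$ with $\int_0^1\varpi(s)s^{-1-2\alpha}ds<\infty$. This hypothesis still makes the velocity Lipschitz. They left open whether regular level sets permit significantly rougher solutions, and pointed out that the available estimates for $N$ nested patches degenerate as $N\to\infty$.

We resolve this question here for data whose level sets foliate annuli. The answer depends on the number
\[
\kappa:=2\alpha-\gamma,
\]
where $\gamma\ge0$ is the H\"older exponent of the data and $\gamma=0$ means that they are only bounded. Theorem~\ref{T1} shows that \emph{the equation is locally well-posed when $\kappa\in(0,1)$ and the level sets are of Gevrey class $\sigma\le\frac1\kappa$}. So for $\alpha<\frac12$ the values of $\theta$ on its level sets may be prescribed by any bounded measurable function. Theorem~\ref{T2} shows that \emph{this fails for every $\sigma>\frac1\kappa$} when $\alpha\le\frac12$. In particular, $C^\infty$ level sets alone do not allow one to lower the exponent $2\alpha$ in \cite{JZ} at all.

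The threshold has a simple origin. A filament of width $w$ and height $w^\gamma$ has bounded $C^\gamma$ norm, and its Kelvin--Helmholtz instability amplifies waves of frequency $w^{-1}$ at a rate comparable to $w^{-\kappa}$. Gevrey regularity of index $\frac1\kappa$ is just enough to absorb such growth. The content of Theorem~\ref{T1} is that no profile and no nonlinear interaction does worse.

Propagation of regularity along a family of curves goes back to Chemin's work on striated vorticity \cite{Che}. In that setting the velocity turns out to be Lipschitz, while ours is in general only $C^{1-\kappa}$. The closest earlier results that we know construct thin layers of analytic type around a single curve, on time intervals independent of their width. This was done for the Euler equation in \cite{BP,CLS}, and for the SQG equation by Fefferman and Rodrigo \cite{FR} (see also \cite{KR}). Our data may instead jump or oscillate at all scales and on a dense set of curves. The overall picture resembles that for the Prandtl equation without monotonicity \cite{DG,GD}.

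We use the notion of solution from \cite{JZ}. The requirement on $u$ below only matters when $\alpha\ge\frac12$.

\begin{definition}\label{D1}
A \emph{Lagrangian solution} to \eqref{1.1}--\eqref{1.2} on an interval $I\ni0$ with datum $\theta^0\in L^1(\R^2)\cap L^\infty(\R^2)$ is a family $\theta^t=\theta^0\circ(\Phi^t)^{-1}$ such that $u(\theta^t;x)$ is bounded and continuous in $(t,x)$, each $\Phi^t$ is a measure-preserving homeomorphism of $\R^2$, and
\[
\partial_t\Phi^t=u(\theta^t)\circ\Phi^t,\qquad \Phi^0=\mathrm{Id}.
\]
\end{definition}

We will describe level sets as graphs in fixed area-preserving charts. Let $\T:=\R/2\pi\mathbb Z$. We interpret $C^0$ as the space of bounded Borel functions and $C^1$ as that of bounded Lipschitz ones when they appear as $C^\gamma$.

\begin{definition}\label{D2}
Let $\gamma\in[0,1]$, $\sigma>1$, and $M\ge1$. A function $\theta$ with $\norm{\theta}_{L^1}\le M$ is \emph{$(\gamma,\sigma,M)$-layered} if there are at most countably many triples $(\Xi_i,h_i,f_i)$ with the following properties.

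(a) The \emph{charts} $\Xi_i:\T\times Y_i\to\R^2$ are smooth and have disjoint images, with $Y_i$ compact intervals of length at most $M$. Moreover, $|\det D\Xi_i|=1$,
\[
|\Xi_i(P)-\Xi_i(P')|\ge M^{-1}|P-P'|,\qquad\text{and}\qquad \norm{D^m\Xi_i}_{L^\infty}\le M^m\,m!^\sigma\quad(m\ge1).
\]

(b) The functions $h_i:\T\times[-3,3]\to Y_i$ of $(s,\lambda)$ are Lipschitz, they stay at distance at least $M^{-1}$ from $\partial Y_i$, and
\[
\partial_\lambda h_i\ge M^{-1},\qquad \norm{\partial_s^m\nabla h_i}_{L^\infty}\le M^{m+1}m!^\sigma\quad(m\ge0).
\]
We let $Z_i(s,\lambda):=\Xi_i(s,h_i(s,\lambda))$ and call the closed curves $Z_i(\cdot,\lambda)$ \emph{leaves}.

(c) The \emph{profiles} $f_i$ satisfy $\norm{f_i}_{C^\gamma}\le M$ and are constant on $[-3,-1]$ and on $[1,3]$. We have $\theta(Z_i(s,\lambda))=f_i(\lambda)$, and $\theta$ is locally constant outside the \emph{cores} $Z_i(\T\times[-1,1])$.

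A Lagrangian solution on $I$ is \emph{$(\gamma,\sigma,M)$-layered} if all $\theta^t$ are, with time-independent charts and profiles and some functions $h_i^t$, and $\Phi^t$ maps the leaf $Z_i^0(\cdot,\lambda)$ onto $Z_i^t(\cdot,\lambda)$ for all $(t,i,\lambda)$.
\end{definition}

{\it Remarks.} 1. The basic example is an integrable $\theta=F\circ\varphi$. Here $\varphi$ is a Gevrey-$\sigma$ (for instance, analytic) function, $\Lambda$ is a compact interval such that $\varphi^{-1}(\Lambda)$ is compact and contains no critical points, and $F\in C^\gamma(\R)$ is locally constant outside a compact subinterval of the interior of $\Lambda$. The charts are action-angle coordinates of $\varphi$ on the components of $\varphi^{-1}(\Lambda)$, and the $h_i$ do not depend on $s$.
\smallskip

2. Only one derivative across the leaves is required of $h_i$, and no regularity beyond $C^\gamma$ is required of $f_i$. On the other hand, extrema at which leaves would shrink to points must be flat, as in part (iii) of the main result of \cite{JZ}, and so must saddles.
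\smallskip

Here is our main result.

\begin{theorem}\label{T1}
Let $\alpha\in(0,1)$ and $\gamma\in[0,1]$ be such that $\kappa=2\alpha-\gamma\in(0,1)$. Let $\sigma\in(1,\frac1\kappa]$ and $M\ge1$.

(i) There are $T>0$ and $M'\ge M$, depending only on $(\alpha,\gamma,\sigma,M)$, such that every $(\gamma,\sigma,M)$-layered $\theta^0$ is the initial datum of a $(\gamma,\sigma,M')$-layered solution to \eqref{1.1}--\eqref{1.2} on $[-T,T]$. Its velocity is bounded in $C^{1-\kappa}(\R^2)$.

(ii) If two $(\gamma,\sigma,M)$-layered solutions on an interval $I\ni0$ have the same charts and profiles, then $D(t):=\sup_i\|h_i^t-\tilde h_i^t\|_{W^{1,\infty}}$ satisfies
\[
D(t)\le C\,D(0)^{\exp(-C|t|)}
\]
on $I$, with $C$ depending only on $(\alpha,\gamma,\sigma,M)$. Moreover, any two $(\gamma,\sigma,M)$-layered solutions with the same initial datum coincide, even if their charts differ.
\end{theorem}

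{\it Remarks.} 1. Let $\alpha<\frac12$, $\sigma=\frac1{2\alpha}$, and $\theta^0=F\circ\varphi$ as above. Rescaling time shows that the lifespan is at least $c\norm{F}_{L^\infty}^{-1}$, where $c>0$ depends only on $\alpha$, $\varphi$, and the two intervals. This covers any number of patches bounded by level curves of $\varphi$, with any signs and arbitrarily small gaps. It also covers smooth data with arbitrarily large gradients, and nowhere continuous profiles.
\smallskip

2. For the SQG equation the theorem applies to $C^\gamma$ data with any $\gamma\in(0,1)$ and Gevrey-$\frac1{1-\gamma}$ level sets. This is almost a full derivative below the space $C^1$, in which the equation is ill-posed \cite{CM}.
\smallskip

To state the converse, recall that the \emph{total curvature} $\TC(\Gamma)$ of a closed curve $\Gamma$ is the supremum, over all inscribed polygons, of the sums of their exterior angles. For a smooth curve it is the integral of the absolute value of its curvature \cite{Mil}. Hence $\TC(\Gamma)^2$ is a lower bound for the scale-invariant quantity $\ell(\Gamma)\norm{\Gamma}_{\dot H^2}^2$ (length times the squared $L^2$ norm of the curvature) that is propagated in \cite{JZ}.

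\begin{theorem}\label{T2}
Let $\alpha\in(0,\frac12]$, $\gamma\in[0,2\alpha)$, and $\sigma>\frac1\kappa$. Then there are $M\ge1$ and positive $t_n\to0$ for which the following hold.

(i) There are $(\gamma,\sigma,M)$-layered $\theta_n^0\in C_c^\infty(\R^2)$, all with the same single chart, such that the corresponding smooth solution to \eqref{1.1}--\eqref{1.2} exists on $[0,t_n]$ and has a level curve of total curvature at least $n$ at time $t_n$.

(ii) There is a $(\gamma,\sigma,M)$-layered $\theta^0\in C^\infty(\R^2)$ such that every Lagrangian solution with this datum, on any interval $[0,T]$, satisfies
\[
\lim_{n\to\infty}\ \sup_{i,\lambda}\ \TC\big(\Phi^{t_n}\circ Z_i^0(\cdot,\lambda)\big)=\infty.
\]
In particular, no layered solution has this initial datum.
\end{theorem}

{\it Remark.} The datum in (ii) has unbounded support, and (i) is its compactly supported counterpart. We do not address optimality for $\alpha>\frac12$, nor uniqueness among solutions that are not layered.
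\smallskip

The proof of Theorem~\ref{T1} rests on one observation. When the leaves are viewed as graphs, $\nabla h$ solves a conservation law along each leaf, and its coefficients are $1-\kappa$ tangential derivatives smoother than $\nabla h$ (Lemmas \ref{L2.2} and \ref{L2.3}). The resulting loss of $\kappa$ derivatives is absorbed by a shrinking Gevrey radius, a device familiar from \cite{LO}. In the difference estimate, $\sigma\kappa\le1$ becomes the Osgood condition used in \cite{Yud}. Theorem~\ref{T2} is a nonlinear version of Rayleigh's instability of a strip, whose linear theory for SQG and g-SQG can be found in \cite{HPGS,HSZ}. We control high norms by the growing mode, in the spirit of \cite{BGS}, and we glue distant pieces as in \cite{BL}.

\section{Proof of Theorem~\ref{T1}(i)}\label{S2}

In this section and the next, $C$ denotes constants that depend only on $(\alpha,\gamma,\sigma,M)$. We drop the index $i$, and $\norm{\cdot}$ is the essential supremum over all variables other than time, including $i$. The symmetry $(t,\theta)\mapsto(-t,-\theta)$ allows us to consider only $t\ge0$.

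Fix a Gevrey-$\sigma$ function $\chi$ that equals $1$ on $(-\infty,\frac12]$ and $0$ on $[1,\infty)$. With $B:=\nabla^\perp K$, let
\[
B^J(x):=\big(1-\chi(2^J|x|)\big)B(x)\qquad\text{and}\qquad B_j:=B^{j+1}-B^j.
\]
These kernels are odd and divergence-free, and $u(\theta)=\lim_{J\to\infty}B^J*\theta$ in distributions. We write $B^\infty*\theta:=u(\theta)$. Throughout we let $\delta:=2^{-j}$, so that $B_j(x)=\delta^{-1-2\alpha}B_0(x/\delta)$ is supported in $\{|x|\le\delta\}$.

Fix the charts and profiles of $\theta^0$. We call a pair $(\theta,h)$ \emph{admissible} if Definition~\ref{D2}(c) holds, $\norm{\theta}_{L^1}\le C$, each $\partial_s^m\nabla h$ is bounded, and
\begin{equation}\label{2.1}
\operatorname{dist}(h,\partial Y)\ge\frac1{2M},\qquad \partial_\lambda h\ge\frac1{2M},\qquad |\nabla h|\le2M.
\end{equation}
Then each $Z$ is bi-Lipschitz with constant $C$. Let $\Omega$ be the union of the sets $Z(\T\times[-2,2])$. There is $j_0$, depending only on $M$, such that a ball of radius $2^{-j_0}$ centered in $\Omega$ lies in a single annulus $Z(\T\times[-3,3])$, while one centered outside $\Omega$ meets no core. In particular, $B_j*\theta=0$ outside $\Omega$ for all $j\ge j_0$. We denote
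\[
\rho:=\partial_\lambda h,\qquad W:=\nabla h=(\partial_sh,\rho),\qquad E:=(D\Xi)^{-1}(s,h).
\]

Gevrey norms will be handled via majorants. For a function $g$ of $s$ and of other parameters, define the formal series
\[
\ser g:=\sum_{m\ge0}\frac{\norm{\partial_s^mg}}{m!^\sigma}\,r^m,
\]
and let $\ser g_+$ be the same series without its constant term. We write $\ll$ for coefficientwise inequality. The Leibniz rule gives $\ser{g_1g_2}\ll\ser{g_1}\ser{g_2}$. If $\norm{D^nG}\le A^{n+1}n!^\sigma$ for all $n\ge0$, then
\begin{equation}\label{2.2}
\ser{G\circ g}\ll A\sum_{n\ge0}\big(A\ser g_+\big)^n.
\end{equation}
This follows from the Fa\`a di Bruno formula and $n!\,m_1!\cdots m_n!\le(m_1+\dots+m_n)!$ for $m_1,\dots,m_n\ge1$.

Let $\omega:=r+\ser W_+$, and call $g$ \emph{tame} if
\[
\ser g\ll\frac{C}{1-C\omega}.
\]
Sums and products of tame functions are tame. Since $\omega$ has no constant term, \eqref{2.2} shows that $G\circ g$ is tame whenever $A\le C$ and $\ser g_+\ll C\omega/(1-C\omega)$. The last bound holds for tame $g$, and also when $\partial_sg$ is tame. Hence $W$, $\nabla Z$, $E$, and $\partial_sE$ are tame, and so is $G\circ Z$ for any $G$ as above. (The entries of $(D\Xi)^{-1}$ are those of $D\Xi$ up to signs.)

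\begin{lemma}\label{L2.1}
If $(\theta,h)$ is admissible, then the functions
\[
\delta^{\kappa-1}(B_j*\theta)\circ Z\qquad\text{and}\qquad\delta^{\kappa}(DB_j*\theta)\circ Z
\]
are tame, uniformly in $j\ge j_0$. So are $(B^{j_0}*\theta)\circ Z$ and $(DB^{j_0}*\theta)\circ Z$.
\end{lemma}

\begin{proof}
The last claim holds because $\|D^n(B^{j_0}*\theta)\|\le C^{n+1}n!^\sigma\norm{\theta}_{L^1}$. The first two functions vanish when $|\lambda|>2$, so let $|\lambda|\le2$. Since $B_j$ has zero mean and the Jacobian of $Z$ is $\rho$, we have
\begin{equation}\label{2.3}
(B_j*\theta)(Z(s,\lambda))=\frac1{\delta^{1+2\alpha}}\iint B_0\left(\frac{Z(s,\lambda)-Z(s-z,\lambda')}\delta\right)\big(f(\lambda')-f(\lambda)\big)\,\rho(s-z,\lambda')\,dz\,d\lambda'.
\end{equation}
The integral may be restricted to $|z|,|\lambda'-\lambda|\le C\delta$, a set that does not depend on $s$. On this set, the $m$-th derivative in $s$ of the argument of $B_0$ is at most $C\norm{\partial_s^m\nabla Z}$, with $C$ independent of $m$. That argument is therefore tame, and so is the product of $B_0(\cdots)$ and $\rho$. The remaining factor does not depend on $s$ and is at most $C\delta^\gamma$. The first claim follows from $\delta^{-1-2\alpha}\delta^2\delta^\gamma=\delta^{1-\kappa}$.

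The kernel $DB_j$ has zero mean too. So \eqref{2.3} holds for it with $\delta^{-2-2\alpha}DB_0$ in place of $\delta^{-1-2\alpha}B_0$, which yields the second claim.
\end{proof}

In particular, $\norm{B_j*\theta}\le C\delta^{1-\kappa}$ and $\norm{DB_j*\theta}\le C\delta^{-\kappa}$ on all of $\R^2$. Summing over $j$ gives
\begin{equation}\label{2.4}
\norm{B^J*\theta}_{C^{1-\kappa}}\le C\qquad\text{and}\qquad\norm{u(\theta)-B^J*\theta}\le C2^{-(1-\kappa)J}
\end{equation}
for $J\ge j_0$. For $J\in(j_0,\infty]$, let
\[
g=(a,b):=E\,(B^J*\theta)\circ Z
\]
be the components of the velocity on the leaves, expressed in the chart. The next lemma shows that $\partial_sg$ costs only $\kappa$ derivatives more than $W$.

\begin{lemma}\label{L2.2}
There is $C_0\ge1$, depending only on $(\alpha,\gamma,\sigma,M)$, with the following property. Let $M_m$ be the coefficients of the series $C_0/(1-C_0\omega)$ and let $G_m:=m!^{-\sigma}\norm{\partial_s^{m+1}g}$. Then $\norm g\le C$, and for all $m\ge0$ we have
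\[
G_m\le C(m+1)^{\sigma\kappa}(M_m+M_{m+1})\qquad\text{and}\qquad G_m\le C2^{\kappa J}M_m.
\]
\end{lemma}

\begin{proof}
Write $g=g_*+\sum_{j_0\le j<J}g_j$, where $g_*$ and $g_j$ are defined with the kernels $B^{j_0}$ and $B_j$. We have
\begin{equation}\label{2.5}
\partial_sg_j=\partial_sE\,(B_j*\theta)\circ Z+E\,\big((DB_j*\theta)\circ Z\big)\,\partial_sZ,
\end{equation}
and similarly for $g_*$. By Lemma~\ref{L2.1}, the functions $\delta^{\kappa-1}g_j$, $\delta^\kappa\partial_sg_j$, $g_*$, and $\partial_sg_*$ are tame with a common constant $C_0$. Hence
\[
\frac{\norm{\partial_s^{m+1}g_j}}{m!^\sigma}\le\min\left\{\delta^{-\kappa}M_m,\ \delta^{1-\kappa}(m+1)^\sigma M_{m+1}\right\}.
\]
We use the first bound when $\delta\ge(m+1)^{-\sigma}$ and the second one otherwise. Both resulting sums are geometric because $\kappa\in(0,1)$, and we get the first estimate on $G_m$. Using the first bound for all $j$ gives the second.
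\end{proof}

\begin{lemma}\label{L2.3}
Assume that $(\theta^t,h^t)$ are admissible, with time-independent bounds on each $\partial_s^m\nabla h^t$. If the leaves are transported by a continuous velocity $B^J*\theta^t$ with $J\in(j_0,\infty]$, then
\begin{equation}\label{2.6}
\partial_th+a\,\partial_sh=b\qquad\text{and}\qquad\partial_tW+\partial_s(aW)=(\partial_sb,0).
\end{equation}
\end{lemma}

\begin{proof}
The first equation says that the graph $y=h^t(s,\lambda)$ is transported. Its derivative in $s$ is the first component of the second equation. Since $|\det D\Xi|=1$, the velocity in the chart is continuous and divergence-free, so it locally equals $(\partial_y\psi,-\partial_s\psi)$ for a continuously differentiable $\psi$. With $\Psi(s,\lambda):=\psi(s,h(s,\lambda))$, we have $\partial_s\Psi=a\,\partial_sh-b=-\partial_th$ and $\partial_\lambda\Psi=a\rho$. Therefore $\partial_t\rho=-\partial_s(a\rho)$ in distributions.
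\end{proof}

All terms in \eqref{2.6} and their derivatives in $s$ are bounded. So for almost every $\lambda$, these equations and their derivatives in $s$ can be integrated along the characteristics $\dot s=a$.

For finite $J>j_0$, let $\theta_J$ be the Lagrangian solution with datum $\theta^0$ and velocity $B^J*\theta_J$, and let $\Phi_J$ be its flow map. The kernel $B^J$ is bounded with all its derivatives. So Picard iteration gives a unique global solution, and $\Phi_J^t$ are measure-preserving diffeomorphisms whose derivatives are bounded, locally uniformly in time (cf.\ \cite[Section~2]{JZ}). The transported leaves are thus graphs of functions $h_J^t$ with $(\theta_J^t,h_J^t)$ admissible, at first for a short time and then for as long as the inequalities \eqref{2.1} remain strict.

\begin{proposition}\label{P2.4}
There is $T>0$, depending only on $(\alpha,\gamma,\sigma,M)$, such that for all $J>j_0$ and $t\in[0,T]$ the pair $(\theta_J^t,h_J^t)$ is admissible and
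\[
\norm{\partial_s^m\nabla h_J^t}\le C^{m+1}m!^\sigma\qquad(m\ge0).
\]
\end{proposition}

\begin{proof}
Fix $J$ and let $W_m(t):=m!^{-\sigma}\norm{\partial_s^mW}$, which is a Lipschitz function of $t$. By \eqref{2.6},
\[
(\partial_t+a\partial_s)\partial_s^mW=(\partial_s^{m+1}b,0)-\sum_{l=0}^m\binom{m+1}{l+1}\partial_s^{l+1}a\,\partial_s^{m-l}W.
\]
Since
\[
\binom{m+1}{l+1}\binom ml^{-\sigma}\le\frac{m+1}{l+1}=1+\frac{m-l}{l+1},
\]
it follows that for almost every $t$,
\begin{equation}\label{2.7}
|W_m'|\le G_m+\sum_{l=0}^mG_lW_{m-l}+\sum_{l=0}^m\frac{G_l}{l+1}\,(m-l)W_{m-l}.
\end{equation}

Pick any $n\ge2^J$ and let
\[
\cW(t,r):=\sum_{m=0}^nW_m(t)r^m,\qquad\omega_n:=r+\cW-W_0,\qquad\cM:=\frac{C_0}{1-C_0\omega_n}.
\]
The Taylor coefficients of $\cM$ in $r$ are non-negative, and those of order $m\le n$ equal $M_m$. Definition~\ref{D2}(b) gives $r_0\in(0,1]$, independent of $J$ and $n$, such that $\omega_n(0,r_0)\le\frac1{4C_0}$. Consider any $(t,r)$ for which \eqref{2.1} holds and
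\begin{equation}\label{2.8}
r\in[\tfrac12r_0,r_0],\qquad\omega_n(t,r)\le\frac1{2C_0}.
\end{equation}
Then $\cW\le C$, $\cM\le C$, and $\partial_r\cM\le C(1+\partial_r\cW)$. Lemma~\ref{L2.2} and $\sigma\kappa\le1$ show that
\[
G_m\le C(m+1)(M_m+M_{m+1})\quad(m<n)\qquad\text{and}\qquad G_n\le C(n+1)M_n,
\]
where the second bound uses $n\ge2^J$. Consequently,
\[
\sum_{m=0}^nG_mr^m\le C(\cM+\partial_r\cM)\le C(1+\partial_r\cW)\qquad\text{and}\qquad\sum_{m=0}^n\frac{G_m}{m+1}r^{m+1}\le C\cM\le C.
\]
Multiplying \eqref{2.7} by $r^m$ and summing over $m\le n$ now yields
\[
\partial_t\cW\le C_1(1+\partial_r\cW),
\]
with $C_1$ independent of $J$ and $n$. So for $r(t):=r_0-C_1t$ we have $\frac d{dt}\cW(t,r(t))\le C_1$ as long as \eqref{2.1} and \eqref{2.8} hold.

Under the same conditions we have $W_1\le\omega_n/r\le C$, and hence $G_0\le C$. Then \eqref{2.6} shows that $h$, $W_0$, and $\operatorname{ess\,inf}\rho$ change at rates at most $C$. Thus $\omega_n(t,r(t))\le\frac1{4C_0}+Ct$. By continuity, \eqref{2.1} and \eqref{2.8} with $r=r(t)$ persist on an interval $[0,T]$ independent of $J$ and $n$. We obtain $W_m(t)\le C(2/r_0)^m$ for all $m\le n$, and $n$ was arbitrarily large.
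\end{proof}

It remains to let $J\to\infty$. We first check that the flow maps are equicontinuous. A trajectory on a leaf solves $\dot s=a(t,s,\lambda)$ with $\lambda$ constant. The function $a$ is uniformly Lipschitz in $s$ because $G_0\le C$, and it is uniformly H\"older in $\lambda$ by \eqref{2.4}. So $\Phi_J^t$ and their inverses are uniformly H\"older on the annuli. A trajectory that starts outside $\Omega$ stays outside the transported $\Omega$, where the velocity coincides with the uniformly Lipschitz field $B^{j_0}*\theta_J^t$. Any two points at distance less than $2^{-j_0}$ either lie in one annulus or both lie outside $\Omega$. This and \eqref{2.4} give equicontinuity of $\Phi_J$ and $\Phi_J^{-1}$ in $(t,x)$.

Along a subsequence, these maps converge locally uniformly to mutually inverse measure-preserving homeomorphisms $\Phi^t$ and $(\Phi^t)^{-1}$. We may also assume that $h_J\to h$ uniformly in each chart. Let $\theta^t:=\theta^0\circ(\Phi^t)^{-1}$. Approximating $\theta^0$ in $L^1$ by continuous compactly supported functions shows that $\theta_J^t\to\theta^t$ in $L^1$, uniformly in $t$. The bounds in Proposition~\ref{P2.4} and \eqref{2.1} pass to the limit, and $\Phi^t$ maps leaves onto leaves. So each $\theta^t$ is $(\gamma,\sigma,M')$-layered with $M'\le C$.

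For each fixed $J'$ we have $B^{J'}*\theta_J^t\to B^{J'}*\theta^t$ uniformly in $(t,x)$. Then \eqref{2.4} shows that $B^J*\theta_J^t\to u(\theta^t)$ uniformly as well. We can therefore pass to the limit in the integral equation for $\Phi_J$, and Theorem~\ref{T1}(i) follows.

\section{Proof of Theorem~\ref{T1}(ii)}\label{S3}

Consider two solutions as in the first claim. Let $g=(a,b)$ and $\tilde g=(\tilde a,\tilde b)$ be their velocities in the charts, as defined in Section~\ref{S2} with $J=\infty$.

\begin{lemma}\label{L3.1}
At any time with $D>0$ we have
\[
\norm{\tilde g-g}\le CD\qquad\text{and}\qquad\norm{\partial_s(\tilde g-g)}\le CD\,\big(\log(e+D^{-1})\big)^{\sigma\kappa}.
\]
\end{lemma}

\begin{proof}
Let $m:=\lceil\log(e+D^{-1})\rceil\ge2$, so that $D^{-1/m}\le e$. The Landau--Kolmogorov inequality $\norm{\phi'}\le2\norm\phi^{1-1/m}\|\phi^{(m)}\|^{1/m}$ and Definition~\ref{D2}(b) give
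\begin{equation}\label{3.1}
\|\partial_s(\tilde W-W)\|\le CDm^\sigma.
\end{equation}

For $\tau\in[0,1]$ let $h_\tau:=(1-\tau)h+\tau\tilde h$, which also satisfies Definition~\ref{D2}(b). The functions $\theta$ and $\tilde\theta$ agree near the boundaries of the charts and are locally constant outside the charts, so they agree there. Let $\theta_\tau$ equal them outside the charts. Inside a chart, let it equal $f(\lambda)$ on the graph of $h_\tau(\cdot,\lambda)$, $f(-3)$ below all these graphs, and $f(3)$ above them. We have $|f_i(\pm3)|\le\norm{f_i}_{L^1}$ and $\sum_i\norm{f_i}_{L^1}\le C$. Hence $(\theta_\tau,h_\tau)$ is admissible, and it defines $Z$, $E$, $g_*$, and $g_j$ as functions of $\tau$.

By \eqref{3.1}, we have
\[
|\partial_\tau Z|+|\partial_\tau\nabla Z|+|\partial_\tau E|+|\partial_\tau\partial_sE|\le CD,\qquad|\partial_s\nabla Z|\le C,\qquad|\partial_\tau\partial_s\nabla Z|\le CDm^\sigma.
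\]
So the derivatives $\partial_s$, $\partial_\tau$, and $\partial_\tau\partial_s$ of both $\rho$ and the argument of $B_0$ in \eqref{2.3} are bounded by $C$, $CD$, and $CDm^\sigma$, respectively. Differentiating \eqref{2.3} thus yields
\[
|\partial_\tau g_j|\le CD\delta^{1-\kappa}\qquad\text{and}\qquad|\partial_\tau\partial_sg_j|\le CD\delta^{1-\kappa}m^\sigma.
\]
If we instead use \eqref{2.5} and differentiate the formulas for $(B_j*\theta_\tau)\circ Z$ and $(DB_j*\theta_\tau)\circ Z$ only in $\tau$, we get
\[
|\partial_\tau\partial_sg_j|\le CD\delta^{-\kappa}.
\]

Changing variables in each chart shows that
\[
\Big|\partial_\tau\int\zeta\,\theta_\tau\,dx\Big|\le CD\norm\zeta_{W^{1,\infty}}\sum_i\norm{f_i}_{L^1}
\]
for any smooth $\zeta$. We apply this to translates of $B^{j_0}$ and $DB^{j_0}$, and obtain $|\partial_\tau g_*|+|\partial_\tau\partial_sg_*|\le CD$. Since
\[
\sum_{j\ge0}\min\{\delta^{-\kappa},\delta^{1-\kappa}m^\sigma\}\le Cm^{\sigma\kappa},
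\]
the lemma follows by summing over $j$ and integrating in $\tau$.
\end{proof}

Subtracting the equations \eqref{2.6} for the two solutions gives
\begin{align*}
(\partial_t+\tilde a\partial_s)(\tilde h-h)&=\tilde b-b-(\tilde a-a)\partial_sh,\\
(\partial_t+\tilde a\partial_s)(\tilde W-W)&=\big(\partial_s(\tilde b-b),0\big)-\partial_s\big((\tilde a-a)W\big)-\partial_s\tilde a\,(\tilde W-W).
\end{align*}
We have $\norm{\partial_sW}\le C$, and $\norm{\partial_s\tilde a}\le C$ by Lemma~\ref{L2.2}. So Lemma~\ref{L3.1} and $\sigma\kappa\le1$ show that
\[
D(t)\le D(0)+C\int_0^tD(t')\log\big(e+D(t')^{-1}\big)\,dt'.
\]
As $D\le C$, Osgood's lemma yields the first claim of Theorem~\ref{T1}(ii).

Now let $\theta$ be any layered solution. By what we just proved, every subsequential limit of the $\theta_J$ from Section~\ref{S2} equals $\theta$ on a short time interval. Hence $\theta_J^t\to\theta^t$ in $L^1$ on that interval. But $\theta_J$ depends only on $\theta^0$, and not on its charts or leaves. So two layered solutions with the same datum agree for a time that depends only on $(\alpha,\gamma,\sigma,M)$. Repeating this argument finishes the proof.

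\section{Proof of Theorem~\ref{T2}(i)}\label{S4}

From now on $\alpha\in(0,\frac12]$. We will use the classical local theory \cite{CCW,CMT}: each $\theta^0\in C_c^\infty(\R^2)$ has a unique smooth solution, which can be continued as long as its $H^3$ norm stays bounded.

We first study a ring of unit width and large radius, and rescale it at the end. Let $\xi>0$ be a number that is fixed in Lemma~\ref{L4.1} below. For a large integer $k$, let $R:=k/\xi$ and $L:=2\pi R$, and introduce coordinates $(X,y)$, with $X\in\R/L\mathbb Z$, by
\[
x=\sqrt{R^2+2Ry}\,\big(\cos\tfrac XR,\sin\tfrac XR\big).
\]
Then $dx=dX\,dy$, and $\partial_X=R^{-1}x^\perp\cdot\nabla$ commutes with convolution with $K$. For any function $n(y)$ we have
\begin{equation}\label{4.1}
\nabla^\perp n\cdot\nabla\psi=-\nabla^\perp\psi\cdot\nabla n=n'(y)\,\partial_X\psi.
\end{equation}
Let $\cA:=\{|y|\le2\}$. Below, $C$ and $c$ are positive constants depending only on $\alpha$ and on fixed cutoff functions. Constants $C_\eps$ may also depend on the parameters $\eps$ and $\eta$ introduced later, but no constant depends on $k$.

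Fix a smooth even probability density $\phi$ that is positive exactly on $(-1,1)$. For $\eps\in(0,\frac18)$ let
\[
\phi_\pm(y):=\frac1\eps\phi\Big(\frac{y\mp1}\eps\Big),\qquad F(y):=\int_{-\infty}^y(\phi_--\phi_+),\qquad S_\pm:=\{|y\mp1|\le2\eps\}.
\]
Then $\bar\theta:=F(y)$ is a steady solution, and $u(\bar\theta)\cdot\nabla=V(y)\partial_X$ with $V:=\partial_y(K*\bar\theta)$. For $m\in\mathbb Z\setminus\{0\}$, define operators $\cG_m$ acting on functions $\zeta\in C_c^\infty(-2,2)$ by
\[
K*\big(e^{\pm im\xi X}\zeta(y)\big)=-e^{\pm im\xi X}(\cG_m\zeta)(y).
\]

Their counterparts for a straight strip can be written explicitly. There is $c_\alpha>0$ such that $-K(x)=c_\alpha(4\pi)^{-1/2}\int_0^\infty\tau^{-\alpha-1}e^{-|x|^2/4\tau}d\tau$. With $d\nu:=c_\alpha\tau^{-\alpha-1/2}d\tau$ and $H_\tau(y):=e^{-y^2/4\tau}$, let
\[
\cG^\flat_\xi\zeta:=\int_0^\infty e^{-\tau\xi^2}H_\tau*\zeta\,d\nu\qquad\text{and}\qquad V^\flat:=\int_0^\infty H_\tau*(\phi_+-\phi_-)\,d\nu.
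\]
Let us also define
\[
a_\xi:=\int_0^\infty\big(1-e^{-1/\tau}-e^{-\tau\xi^2}\big)d\nu,\qquad b_\xi:=\int_0^\infty e^{-1/\tau-\tau\xi^2}d\nu,\qquad A_\xi:=\begin{pmatrix}a_\xi&-b_\xi\\b_\xi&-a_\xi\end{pmatrix}.
\]

\begin{lemma}\label{L4.1}
There is $\xi>0$ such that $|a_\xi|<b_\xi$, while $a_{m\xi}>0$ for all $m\ge2$ and
\[
\sup_{m\ge2}\frac{b_{m\xi}}{a_{m\xi}}<1.
\]
\end{lemma}

\begin{proof}
As functions of $\xi$, $a_\xi$ is increasing and $b_\xi$ is positive and decreasing. We also have
\[
a_\xi+b_\xi=\int_0^\infty(1-e^{-1/\tau})(1-e^{-\tau\xi^2})\,d\nu>0.
\]
By monotone convergence, $a_\xi-b_\xi$ is negative for small $\xi$ and positive for large $\xi$. So it has a unique zero $\xi_c$, and any $\xi\in(\frac12\xi_c,\xi_c)$ works.
\end{proof}

We fix such a $\xi$. Since $A_\xi^2=(a_\xi^2-b_\xi^2)\mathrm{Id}$, the matrix $-i\xi A_\xi$ has the eigenvalues $\pm\mu$, where $\mu:=\xi(b_\xi^2-a_\xi^2)^{1/2}>0$. Let $e_+$ and $e_-$ be corresponding unit eigenvectors.

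\begin{lemma}\label{L4.2}
(a) For fixed $\eps$, $\zeta$, and $m\ne0$, we have $V\to V^\flat$ and $\cG_m\zeta\to\cG^\flat_{m\xi}\zeta$ in $C^\infty([-2,2])$ as $k\to\infty$.

(b) The integral kernel of $\cG_m$ satisfies $|\cG_m(y,y')|+|\nabla\cG_m(y,y')|\le Cm^{-2}$ whenever $y,y'\in[-2,2]$ and $|y-y'|\ge1$.

(c) If $\vt$ is supported in $\cA$, then $\norm{u(\vt)}_{H^l(\cA)}\le C\norm\vt_{H^l}$ for $l=0,1,2,3$.
\end{lemma}

\begin{proof}
For all $x\in\cA$ and $\Lambda\ge1$ we have
\begin{equation}\label{4.2}
\int_{\cA\cap\{|x-x'|\ge\Lambda/2\}}|x-x'|^{-1-2\alpha}dx'\le C\Lambda^{-2\alpha}.
\end{equation}

(a) Split $K$ into $\chi(|x|/\Lambda)K$ and the remainder, with $\chi$ as in Section~\ref{S2}. The first part is integrable and compactly supported. Its contribution converges smoothly to the corresponding one for the straight strip, because near any point of $\cA$ the coordinates $(X,y)$ converge smoothly to Cartesian ones. Each derivative of order at least one of the remainder is bounded by a multiple of $|x|^{-1-2\alpha}$. The function $V$ involves such a derivative, and $\cG_m\zeta$ does after an integration by parts in $X$. By \eqref{4.2}, the contribution of the remainder is $O(\Lambda^{-2\alpha})$ in each $C^l$ norm, uniformly in $k$, and the same is true for the strip. Finally, integrating the above formula for $K$ in $X$ identifies the quantities for the strip as $\cG^\flat_{m\xi}\zeta$ and $V^\flat$.

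(b) The kernel is the integral of $-K(x-x')e^{im\xi(X'-X)}$ in $X'$, and here $|x-x'|\ge c$. We integrate by parts twice and use \eqref{4.2}.

(c) The kernel $\chi(|x|)B$ gives a bounded operator on $L^2$, since it is integrable for $\alpha<\frac12$ and a truncated Riesz kernel for $\alpha=\frac12$. For the rest of $B$ we use \eqref{4.2} and Schur's test. Derivatives commute with both parts.
\end{proof}

Fix $\zeta\in C_c^\infty((-2,2);\mathbb C)$ that equals a constant $\zeta_\pm$ on $\{|y\mp1|\le\frac14\}$, with $(\zeta_+,-\zeta_-)=e_+$. Let $d:=\exp(-2R^{1/\sigma})$, and define $\theta^0\in C_c^\infty(\R^2)$ by
\begin{equation}\label{4.3}
\theta^0=F(\lambda)\qquad\text{on the curve}\qquad y=\lambda+d\Real\big(\zeta(\lambda)e^{i\xi X}\big).
\end{equation}
Let $\theta$ be the corresponding smooth solution, and put $\vt:=\theta-\bar\theta$ and $v:=u(\vt)$. By uniqueness, $\theta$ is invariant under the rotation by $2\pi/k$, so it is $2\pi/\xi$-periodic in $X$.

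For $l\in(0,1)$, let $y_l^-<0<y_l^+$ be the two solutions to $F(y)=l$. The set $\{\theta^t=l\}$ consists of two closed curves $\Gamma_l^\pm(t)$. By \eqref{4.3} and incompressibility, $\Gamma_l^\pm(t)$ encloses the same area as the circle $\{y=y_l^\pm\}$. We will work on time intervals on which
\begin{equation}\label{4.4}
\Gamma_l^\pm(t)\subseteq S_\pm\qquad\text{for all }l\in(0,1).
\end{equation}
Then $\vt$ is supported in $S_+\cup S_-$. Write $\vt=L^{-1/2}\sum_m\hat\vt_m(y)e^{im\xi X}$ and let
\[
z_m^\pm:=\int_{|y\mp1|\le2\eps}\hat\vt_m\,dy,\qquad z_m:=(z_m^+,z_m^-),\qquad\mathcal E:=\int\vt\,|y|\,dx.
\]
We decompose $z_1=pe_++p_*e_-$, so that $p$ is the amplitude of the growing mode.

\begin{lemma}\label{L4.3}
If \eqref{4.4} holds, then
\[
\norm\vt_{L^2}^2\le\frac C\eps\,\mathcal E\qquad\text{and}\qquad\sum_m|z_m|^2\le\sum_m\|\hat\vt_m\|_{L^1}^2\le C\mathcal E.
\]
\end{lemma}

\begin{proof}
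Let $\vt_l:=\mathbf 1_{\{\theta>l\}}-\mathbf 1_{\{\bar\theta>l\}}$, so that $\vt=\int_0^1\vt_l\,dl$. The equality of areas gives $\int_{S_\pm}\vt_l\,dx=0$. Also, $\vt_l$ has the sign of $|y|-|y_l^\pm|$ on $S_\pm$. Hence
\begin{equation}\label{4.5}
\mathcal E=\sum_\pm\int_0^1\int_{S_\pm}|\vt_l|\,|y-y_l^\pm|\,dx\,dl.
\end{equation}
Now $|y-y_l^\pm|\ge c\eps|\bar\theta-l|$ and $\int_0^1|\vt_l|\,|\bar\theta-l|\,dl=\frac12\vt^2$, which yields the first claim. The second follows from the first, the Parseval identity, and the Schwarz inequality, since $\hat\vt_m$ is supported in a set of length $8\eps$.
\end{proof}

For $\eta\in(0,1)$, let $m_0:=\lceil\eta^{-1}\rceil$ and
\[
q:=|p_*|^2+\sum_{m=2}^{m_0}\Big(|z_m|^2-\frac{2b_{m\xi}}{a_{m\xi}}\Real\big(z_m^+\overline{z_m^-}\big)\Big).
\]
By Lemma~\ref{L4.1}, $|p|^2+q$ is comparable to $\sum_{m=1}^{m_0}|z_m|^2$, with constants independent of $\eta$.

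\begin{lemma}\label{L4.4}
There is $C$ such that for each $\eta\in(0,1)$ the following holds for some $\eps>0$ and all large $k$. As long as \eqref{4.4} holds and $\mathcal E\le R^{-1/4}$, we have
\[
(|p|^2)'\ge2\mu|p|^2-C\eta\mathcal E,\qquad q'\le C\eta\mathcal E,\qquad\mathcal E'\le C(|p|^2+q)+C\eta\mathcal E.
\]
\end{lemma}

\begin{proof}
\textbf{Estimates for $p$ and $q$.} Fix smooth cutoffs $\chi_\pm(y)$ that equal $1$ on $\{|y\mp1|\le\frac14\}$ and vanish outside $\{|y\mp1|\le\frac12\}$. For $m\ge1$ let $\psi:=L^{-1/2}e^{-im\xi X}\chi_\pm(y)$, so that $z_m^\pm=\int\theta\psi\,dx$. Then
\[
(z_m^\pm)'=\int\vt\,V\partial_X\psi\,dx+\int\bar\theta\,v\cdot\nabla\psi\,dx+\int\vt\,v\cdot\nabla\psi\,dx.
\]
By \eqref{4.1}, the second integral equals
\[
\int\psi F'\,\partial_X(K*\vt)\,dx=-\int\vt\,K*(F'\partial_X\psi)\,dx.
\]
Since $\chi_\pm F'=\mp\phi_\pm$, we obtain
\begin{equation}\label{4.6}
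(z_m^\pm)'=-im\xi\int\hat\vt_m\,\big(V\chi_\pm\mp\cG_m\phi_\pm\big)\,dy+\int\vt\,v\cdot\nabla\psi\,dx.
\end{equation}

Lemma~\ref{L4.2}(a) identifies the limit as $k\to\infty$ of the function in parentheses. For the upper sign and $|y-1|\le2\eps$, this limit is
\[
V^\flat-\cG^\flat_{m\xi}\phi_+=\int_0^\infty\Big[\big(1-e^{-\tau m^2\xi^2}\big)H_\tau*\phi_+-H_\tau*\phi_-\Big]d\nu.
\]
The bracket is $O(\min\{\tau,\tau^{-1}\})$, uniformly in $\eps$ and these $y$. By dominated convergence, the integral tends to $a_{m\xi}$ as $\eps\to0$, uniformly in these $y$. For $|y+1|\le2\eps$ the limit in $k$ is $-\cG^\flat_{m\xi}\phi_+$, which tends to $-b_{m\xi}$. By symmetry, for the lower sign we get $b_{m\xi}$ near $y=1$ and $-a_{m\xi}$ near $y=-1$.

Lemmas \ref{L4.2}(c) and \ref{L4.3} bound the last term in \eqref{4.6} by $C_\eps\mathcal E\le C_\eps R^{-1/8}\mathcal E^{1/2}$ when $m\le m_0$. So if we first take $\eps\le\eta$ small and then $k$ large, Lemma~\ref{L4.3} gives
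\[
\big|z_m'+im\xi A_{m\xi}z_m\big|\le\frac\eta{m_0}\,\mathcal E^{1/2}\qquad(1\le m\le m_0).
\]
For $m=1$ this means that $|p'-\mu p|+|p_*'+\mu p_*|\le C\eta\mathcal E^{1/2}$. For $m\ge2$, the matrix $A_{m\xi}$ is $\operatorname{diag}(1,-1)$ times a real symmetric matrix. The quadratic form of the latter is $a_{m\xi}$ times the $m$-th summand in $q$, and it is conserved by the system $z'=-im\xi A_{m\xi}z$. The first two claims now follow from $|z_m|\le C\mathcal E^{1/2}$.

\textbf{Estimate for $\mathcal E$.} Let $n(y)$ be smooth, supported in $(-2,2)$, and equal to $|y|$ on $S_+\cup S_-$. Then $\mathcal E=\int\vt n\,dx$. We have $u(\bar\theta)\cdot\nabla n=0$, and $\int\bar\theta\,v\cdot\nabla n\,dx=0$ by \eqref{4.1}. So with $\vt^\pm:=\vt\mathbf 1_{S_\pm}$,
\[
\mathcal E'=\int\vt\,v\cdot\nabla n\,dx=-\int(\vt^+-\vt^-)\,\partial_X(K*\vt)\,dx=-2\int\vt^+\,\partial_X(K*\vt^-)\,dx,
\]
where we used that the operator $\partial_XK*$ is antisymmetric. We expand this in Fourier series and replace $\cG_m(y,y')$ by $\cG_m(1,-1)$. Lemmas \ref{L4.2}(b) and \ref{L4.3} then yield
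\[
|\mathcal E'|\le C\sum_{m\ge1}\frac{|z_m|^2}m+C\eps\mathcal E\le C(|p|^2+q)+C\Big(\frac1{m_0}+\eps\Big)\mathcal E,
\]
which proves the last claim.
\end{proof}

We also need to control a norm that guarantees continued smoothness.

\begin{lemma}\label{L4.5}
For each $\eps$ there is $\varrho\in(0,1)$ such that the following holds for all large $k$. As long as \eqref{4.4} holds, the quantity
\[
N:=\Big(\sum_{j+|\beta|\le3}\varrho^{2|\beta|}\big\|\partial_x^\beta\partial_X^j\vt\big\|_{L^2}^2\Big)^{1/2}
\]
is comparable to $\norm\vt_{H^3}$, uniformly in $k$, and satisfies
\[
N'\le\frac\mu4N+C_\eps\norm\vt_{L^2}+C_\eps N^2.
\]
\end{lemma}

\begin{proof}
The coefficients of $\partial_X$ are bounded on $\cA$ and their derivatives are $O(R^{-1})$, which gives the first claim. We have
\[
\partial_t\vt+V\partial_X\vt+u(\vt)\cdot\nabla\bar\theta+v\cdot\nabla\vt=0,
\]
and $\partial_X$ commutes with the linear part of this equation. Apply $\partial_x^\beta\partial_X^j$, multiply by $\varrho^{2|\beta|}w$ with $w:=\partial_x^\beta\partial_X^j\vt$, and integrate.

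\textbf{The shear term.} The field $V\partial_X$ is divergence-free, so only its commutator with $\partial_x^\beta$ contributes. By Lemma~\ref{L4.2}(a), $V$ and its derivatives are bounded on $\cA$ uniformly in $k$. Up to terms with coefficients $O(R^{-1})$, the commutator produces terms $\partial_x^{\beta'}V\,\partial_x^{\beta-\beta'}\partial_X^{j+1}\vt$ with $\beta'\ne0$. These have fewer Cartesian derivatives of $\vt$ than $w$ does, so each gains a factor $\varrho$. The total contribution is at most $C_\eps(\varrho+R^{-1})N^2$, with $C_\eps$ independent of $\varrho$. We fix $\varrho$ so that this is at most $\frac\mu8N^2$ for large $k$.

\textbf{The term $u(\vt)\cdot\nabla\bar\theta$.} If a derivative falls on $\nabla\bar\theta$, then Lemma~\ref{L4.2}(c) bounds the contribution by $C_\eps\norm\vt_{H^2}N$. What remains is $\int w\,u(w)\cdot\nabla\bar\theta\,dx$, and we may assume that $j+|\beta|=3$. Split $B=(B-B^J)+B^J$. By oddness, the first part contributes
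\[
\frac12\iint(B-B^J)(x-x')\cdot\big(\nabla\bar\theta(x)-\nabla\bar\theta(x')\big)\,w(x)w(x')\,dx\,dx',
\]
which is at most $C_\eps2^{-J}\norm w_{L^2}^2$. In the second part we move one derivative from $w$ to $B^J$. Then \eqref{4.2} and Schur's test bound it by a $J$-dependent multiple of $\norm\vt_{H^2}N$. We take $J$ large and use $\norm\vt_{H^2}\le C\norm\vt_{L^2}^{1/3}\norm\vt_{H^3}^{2/3}$. The total contribution is then at most $\frac\mu8N^2+C_\eps\norm\vt_{L^2}N$.

\textbf{The nonlinear term.} Its top order part vanishes because $\nabla\cdot v=0$. The rest is at most $C\norm v_{H^3(\cA)}\norm\vt_{H^3}N\le C_\eps N^3$, by Lemma~\ref{L4.2}(c) and the Sobolev inequalities on $\cA$, whose constants do not depend on $k$.
\end{proof}

\begin{proposition}\label{P4.6}
There is $\eps>0$ such that the following holds for all large $k$. The solution $\theta$ is smooth and satisfies \eqref{4.4} on an interval $[0,\tau_k]$ with $\tau_k\le CR^{1/\sigma}$, and one of the curves $\Gamma_l^\pm(\tau_k)$ has total curvature at least $cR^{1/4}$.
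\end{proposition}

\begin{proof}
By \eqref{4.3}, $\vt^0=-dF'(y)\Real(\zeta(y)e^{i\xi X})+O(d^2)$ in $C^3$, with the implicit constant depending on $\eps$. This, the choice of $\zeta$, and \eqref{4.5} give
\[
|p(0)|=\big(\tfrac12+o(1)\big)d\sqrt L,\qquad q(0)=o(d^2L),\qquad\mathcal E(0)\le Cd^2L,\qquad N(0)\le C_\eps d\sqrt L
\]
as $k\to\infty$. So there is a small $\nu_0\in(0,1)$, independent of $\eta$ and $\eps$, such that
\[
P:=|p|^2-q-\nu_0\mathcal E
\]
is positive at $t=0$ for all large $k$. If $P\ge0$ and the hypotheses of Lemma~\ref{L4.4} hold, then $q\le|p|^2$ and $\mathcal E\le|p|^2/\nu_0$, so that lemma yields
\[
P'\ge\Big(2\mu-C\nu_0-\frac{C\eta}{\nu_0}\Big)|p|^2\qquad\text{and}\qquad(|p|^2)'\ge\Big(2\mu-\frac{C\eta}{\nu_0}\Big)|p|^2.
\]
We decrease $\nu_0$ and then choose $\eta$ so that both parentheses are at least $\mu$. This also fixes $\eps$.

Consider the maximal time interval on which $\theta$ is smooth, \eqref{4.4} holds, $P\ge0$, $|p|\le R^{-1/4}$, and $N\le R^{-1/8}$. On it we have $\mathcal E\le R^{-1/4}$ for large $k$, so $P$ increases and $|p|'\ge\frac\mu2|p|$. Lemma~\ref{L4.3} gives $\norm\vt_{L^2}\le C_\eps|p|$, and then Lemma~\ref{L4.5} shows that
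\[
\Big(\frac N{|p|}\Big)'\le-\frac\mu8\,\frac N{|p|}+C_\eps.
\]
Hence $N\le C_\eps|p|\le C_\eps R^{-1/4}$. The coordinate $y$ of a particle in $\cA$ changes at a rate at most $C\norm v_{L^\infty(\cA)}\le C_\eps|p|$. Since $|p|$ grows exponentially, the total change is at most $C_\eps R^{-1/4}$, which is less than $\frac\eps2$ for large $k$. So the interval can only end at a time $\tau_k$ with $|p(\tau_k)|=R^{-1/4}$. It does end, with $\tau_k\le\frac2\mu\log\frac1d=\frac4\mu R^{1/\sigma}$.

At time $\tau_k$ we have
\[
cR^{-1/4}\le|z_1|\le L^{-1/2}\int_0^1\int|\vt_l|\,dx\,dl\le CL^{1/2}\sup_{l,\pm}\,\max_{\Gamma_l^\pm}|y-y_l^\pm|.
\]
Each $\Gamma_l^\pm$ meets the circle $\{y=y_l^\pm\}$, as they enclose equal areas. So for one of these curves, which we call $\Gamma$, the oscillation of $|x|$ on $\Gamma$ is at least $cR^{-3/4}$.

The curve $\Gamma$ is smooth and simple, winds once around the origin, and is invariant under the rotation by $2\pi/k$. The $k$ rotated copies of any of its points cut it into $k$ arcs, which the rotations permute transitively. So each arc has total curvature $\TC(\Gamma)/k$, and the polar angle changes along it by $2\pi/k$. Its chord has length at most $C$, and $|x|$ oscillates along the chord by at most $C/R$. If $\TC(\Gamma)\le k$, then the direction of the tangent varies along the arc by at most $\TC(\Gamma)/k\le1$. The arc then lies within distance $C\TC(\Gamma)/k$ of its chord, and
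\[
cR^{-3/4}\le\frac{C\TC(\Gamma)}k+\frac CR.
\]
In either case $\TC(\Gamma)\ge cR^{1/4}$ for large $k$.
\end{proof}

We now rescale. The function
\[
\theta_{(k)}(t,x):=R^{-\gamma}\theta(R^\kappa t,Rx)
\]
also solves \eqref{1.1}--\eqref{1.2}. At the time $R^{-\kappa}\tau_k\le CR^{1/\sigma-\kappa}$, which tends to $0$ because $\sigma\kappa>1$, it has a level curve of total curvature at least $cR^{1/4}$.

Consider the chart $\Xi(s,y'):=\sqrt{2y'}(\cos s,\sin s)$ on $\T\times[\frac18,1]$. In it, the initial datum of $\theta_{(k)}$ is given by
\[
f(\lambda)=R^{-\gamma}F\Big(\frac{R\lambda}{12}\Big)\qquad\text{and}\qquad h(s,\lambda)=\frac12+\frac\lambda{12}+\frac dR\Real\Big(\zeta\Big(\frac{R\lambda}{12}\Big)e^{iks}\Big).
\]
We have $\norm f_{C^\gamma}\le C_\eps$. Since $R^me^{-R^{1/\sigma}}\le\sigma^{\sigma m}m!^\sigma$, we also have
\[
\Big\|\partial_s^m\nabla\Big(h-\frac\lambda{12}\Big)\Big\|_{L^\infty}\le Cdk^m\le Ce^{-R^{1/\sigma}}(\xi\sigma^\sigma)^m\,m!^\sigma\qquad(m\ge0).
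\]
So these data are $(\gamma,\sigma,M)$-layered, with $M$ independent of $k$, and their $L^1$ norms are $O(R^{-1})$. Taking $\theta_n:=\theta_{(k_n)}$ for a rapidly increasing sequence $k_n$, and letting $t_n$ be the corresponding times, proves Theorem~\ref{T2}(i).

\section{Proof of Theorem~\ref{T2}(ii)}\label{S5}

Let $\theta_n$ be the solutions from Section~\ref{S4}, with velocities $u_n$ and flow maps $\Phi_n$. We may assume that $\sum_n\|\theta_n^0\|_{L^1}\le1$. Write $\mathbb D_r$ for the disc of radius $r$ centered at the origin. The image of the chart and the supports of $\theta_n^t$ for $t\le t_n$ all lie in $\mathbb D_2$. Constants $C_n$ below depend only on $\theta_n$.

Let $D_n\ge10$ be large numbers to be chosen, and pick points $x_n$ with $|x_n-x_m|\ge D_n+D_m$ for $n\ne m$. Then
\[
\theta^0:=\sum_{n\ge1}\theta_n^0(\cdot-x_n)
\]
is smooth and $(\gamma,\sigma,M)$-layered. Let $\theta$ be any Lagrangian solution on $[0,T]$ with this datum, with velocity $u$ and flow map $\Phi$. Consider any $n$ so large that $t_n\le T$ and $t_n\norm u_{L^\infty}\le1$, and translate so that $x_n=0$.

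\begin{lemma}\label{L5.1}
We have $\norm{\Phi^{t_n}-\Phi_n^{t_n}}_{L^2(\mathbb D_2)}\le C_nD_n^{-1}$.
\end{lemma}

\begin{proof}
For $t\le t_n$, the function $\tilde\theta^t:=\theta_n^0\circ(\Phi^t)^{-1}$ is supported in $\mathbb D_3$, while $\theta^t-\tilde\theta^t$ is supported at distance at least $D_n$ from $\mathbb D_3$. Since $\alpha\le\frac12$, it follows that
\begin{equation}\label{5.1}
\norm{u-u_n}_{L^2(\mathbb D_3)}\le C\|\tilde\theta-\theta_n\|_{L^2}+CD_n^{-1}.
\end{equation}
The $L^2$ norms of $\tilde\theta$ and $\theta_n$ are constant in time, and $\int\tilde\theta^t\theta_n^t\,dx=\int\theta_n^0\,(\theta_n^t\circ\Phi^t)\,dx$. As $u-u_n$ is divergence-free, we get
\[
\frac12\frac d{dt}\|\tilde\theta-\theta_n\|_{L^2}^2=-\int\tilde\theta\,(u-u_n)\cdot\nabla\theta_n\,dx=-\int(\tilde\theta-\theta_n)\,(u-u_n)\cdot\nabla\theta_n\,dx.
\]
Gr\"onwall's inequality and \eqref{5.1} now give $\norm{u-u_n}_{L^2(\mathbb D_3)}\le C_nD_n^{-1}$ on $[0,t_n]$. Finally,
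\[
|\partial_t(\Phi^t-\Phi_n^t)|\le\norm{\nabla u_n}_{L^\infty}|\Phi^t-\Phi_n^t|+|u-u_n|\circ\Phi^t,
\]
and $\Phi^t$ is measure-preserving and maps $\mathbb D_2$ into $\mathbb D_3$. Another use of Gr\"onwall's inequality finishes the proof.
\end{proof}

Let $Z$ parametrize the leaves of $\theta_n^0$. By Theorem~\ref{T2}(i), there are $\lambda_0$ and cyclically ordered points $s_1,\dots,s_l\in\T$ such that the polygon with vertices $\Phi_n^{t_n}(Z(s_j,\lambda_0))$ has exterior angles adding up to more than $n-1$. By continuity, there is $\epsilon_n>0$ such that this remains true when $\lambda_0$ and each $s_j$ change by less than $\epsilon_n$, and each vertex then moves by less than $\epsilon_n$. We take $\epsilon_n$ so small that the cyclic order is also preserved. All these objects depend only on $\theta_n$.

By Lemma~\ref{L5.1} and Chebyshev's inequality, the set of $(s,\lambda)$ for which
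\[
\big|\Phi^{t_n}(Z(s,\lambda))-\Phi_n^{t_n}(Z(s,\lambda))\big|\ge\epsilon_n
\]
has measure at most $C_n(\epsilon_nD_n)^{-2}$. We choose $D_n$ so that this is less than $\epsilon_n^2$, a choice that does not depend on the solution $\theta$. By Fubini's theorem, there is $\lambda$ with $|\lambda-\lambda_0|<\epsilon_n$ for which the corresponding set of $s$ has measure less than $\epsilon_n$. So each $s_j$ is within $\epsilon_n$ of some $s_j'$ outside that set. The polygon with vertices $\Phi^{t_n}(Z(s_j',\lambda))$ then shows that
\[
\TC\big(\Phi^{t_n}\circ Z(\cdot,\lambda)\big)>n-1.
\]
This holds for all large $n$. The leaves of a layered solution have uniformly bounded total curvatures, so the proof of Theorem~\ref{T2}(ii) is complete.

\end{document}
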